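\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\leg}{\ensuremath{\Lambda}}
\newcommand{\ccc}{\ensuremath{\mathbb{C}}}
\newcommand{\rr}{\ensuremath{\mathbb{R}}}
\newcommand{\qq}{\ensuremath{\mathbb{Q}}}
\newcommand{\zz}{\ensuremath{\mathbb{Z}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\def\dfn#1{{\textbf {#1}}}

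\begin{document}

\title[Finiteness of Simply Connected Fillings]{Finiteness of Simply Connected Lagrangian Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} We prove that a closed Legendrian submanifold of the standard contact $S^{2n-1}$, $n \geq 5$, has only finitely many simply connected spin Lagrangian fillings up to smooth isotopy. The method also limits the cohomology rings of spin fillings with $b_1=0$, constrains loops of Legendrians, and gives a finiteness theorem for closed Lagrangians of bounded volume.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A Legendrian submanifold can leave very little freedom to the Lagrangians that it bounds. Chantraine showed that all orientable Lagrangian fillings of a Legendrian knot in $S^3$ have the same genus \cite{chantraine}. In high dimensions, an exact Maslov zero filling of the standard Legendrian sphere is a ball; see \cite{cdgg:concordance, shahul}.

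Uniqueness fails in general. Cao, Gallup, Hayden, and Sabloff constructed, in every dimension greater than one, connected Legendrians with arbitrarily many non-homeomorphic exact fillings \cite{cghs}. There can be infinitely many fillings up to Hamiltonian isotopy \cite{casals-gao, golovko}. Further, for $n \geq 3$, every compact connected $n$-manifold with nonempty boundary and trivial complexified tangent bundle fills some Legendrian in $S^{2n-1}$ \cite{egl}.

For an arbitrary Legendrian, the known bounds concern the size of a filling. The number of Reeb chords bounds the Betti numbers of an exact filling \cite{rizell, ekholm}, and it bounds the stable Morse number if the filling is spin with vanishing Maslov class \cite{drg}. Such bounds leave room for infinitely many manifolds, even simply connected ones with the same homology groups. For instance, for each $k$ there is a simply connected, stably parallelizable $6$-manifold with the homology of $\ccc P^3$ in which the generator of $H^2$ has cube $6k$ \cite{wall:six}. After removing a ball, each of these fills some Legendrian $5$-sphere. Could a single sphere bound all of them? More generally:

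\begin{ques} \label{ques:main}
Does a Legendrian submanifold determine the smooth topology of its Lagrangian fillings up to finitely many possibilities?
\end{ques}

Our main theorem says that it does for simply connected spin fillings, and that the finiteness extends to their embeddings in the ball.

\begin{thm} \label{thm:main}
Let $\leg$ be a closed Legendrian submanifold of $(S^{2n-1},\xi_0)$. If $n \geq 5$, then $\leg$ has only finitely many simply connected spin Lagrangian fillings in $B^{2n}$ up to smooth isotopy fixing $\leg$. If $n=4$, it has only finitely many up to homeomorphism.
\end{thm}

Nothing is assumed about the topology of $\leg$ or the degrees of its Reeb chords, and the fillings need not be decomposable or regular. For $n \leq 3$, a simply connected compact $n$-manifold is already determined by its boundary.

The theorem combines two more precise statements. The first, Theorem~\ref{thm:cochains}, says that the fillings have only finitely many integral cochain algebras. The second, Theorem~\ref{thm:homotopy}, is purely topological: the integral cochains of a simply connected finite complex, regarded only as an associative algebra, determine its homotopy type up to finite ambiguity.

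These results have three further consequences. First, part of the finiteness survives under a much weaker hypothesis on the fundamental group.

\begin{thm} \label{thm:rings}
For $n \geq 2$, the connected spin Lagrangian fillings with $b_1=0$ of a closed Legendrian in $(S^{2n-1},\xi_0)$ realize only finitely many integral cohomology rings.
\end{thm}

Second, loops of Legendrians, which produce the infinite families of \cite{casals-gao}, are constrained by the presence of a simply connected filling.

\begin{thm} \label{thm:loops}
Let $L$ be a simply connected spin Lagrangian filling of $\leg \subset (S^{2n-1},\xi_0)$, with $n \geq 5$. If $\psi$ is the time-one map of a contact isotopy and $\psi(\leg)=\leg$, then some positive power of $\psi|_\leg$ extends to a diffeomorphism of $L$.
\end{thm}

Finally, for closed Lagrangians, a bound on volume can take the place of a fixed boundary. No bound on curvature is required.

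\begin{thm} \label{thm:volume}
Let $W^{2n}$, $n \geq 5$, be a Weinstein domain whose tangent bundle is stably trivial as a complex bundle. For every Riemannian metric on $W$ and every $V>0$, the closed simply connected spin Lagrangian submanifolds of $W$ with volume at most $V$ have only finitely many diffeomorphism types.
\end{thm}

The proofs draw on several existing ideas. The sheaf attached to a filling comes from work of Guillermou \cite{guillermou}, Jin and Treumann \cite{jin-treumann}, and Li \cite{li}; Ekholm and Lekili recover the cochains of a filling by holomorphic curves \cite{ekholm-lekili}. That rigid modules have open orbits, and so are finite in number, is classical over an algebraically closed field \cite{gabriel}; see \cite{eisele} for a $p$-adic counterpart. We need a version over $\zz$. The passage from associative to commutative cochains is a relative form of an argument of Campos, Petersen, Robert-Nicoud, and Wierstra \cite{cprw}. The remaining steps are modeled on Sullivan's classification of manifolds up to finite ambiguity \cite{sullivan}, whose input includes lattices in the homotopy groups that are not available to us in advance.

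Section~\ref{sec:background} attaches a sheaf to each filling, and Section~\ref{sec:rigid} shows that only finitely many sheaves occur. Section~\ref{sec:topology} converts this into Theorem~\ref{thm:main}. Theorems~\ref{thm:rings}, \ref{thm:loops}, and \ref{thm:volume} are derived in Section~\ref{sec:applications}.

\section{Lagrangian Fillings and Sheaves}
\label{sec:background}

This section fixes conventions and sets up the invariant that we use. We take the microlocal theory of sheaves as known; our reference is Kashiwara and Schapira's book \cite{ks}.

\subsection{Fillings and Their Cochains}
\label{ssec:fillings}

Let $n \geq 2$, and let $\leg \subset S^{2n-1}$ be a nonempty closed Legendrian, possibly disconnected. A \dfn{Lagrangian filling} of $\leg$ is a compact, connected, properly embedded Lagrangian $L \subset B^{2n}$ that coincides with the radial cone on $\leg$ near the boundary. When convenient, we extend $L$ to $\ccc^n$ by this cone. We call $L$ \dfn{admissible} if it is spin and $H^1(L;\zz)=0$. An admissible filling is automatically exact with vanishing Maslov class.

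An \dfn{algebra} is an associative differential graded algebra, and $C^*(X)$ is the algebra of integral cochains on $X$. Two algebras with maps to an algebra $C$ are \dfn{equivalent over $C$} if they are joined by a zigzag of quasi-isomorphisms of algebras over $C$. This notion is unaffected when $C$ is replaced by a quasi-isomorphic algebra. Our first goal is to understand $C^*(L)$ as an algebra over $C^*(\leg)$.

This invariant depends only on the abstract pair $(L,\leg)$, so we may make some normalizations while studying it. Fix a point of $S^{2n-1} \setminus \leg$. After a small compactly supported Hamiltonian isotopy, $L$ misses the closed ray through that point. Thus $\leg$ lies in $J^1\rr^{n-1}$, and $L$ lies in the symplectization $\rr_{>0} \times J^1\rr^{n-1}$ with Liouville form $\lambda = s(dz - y\,dx)$. After a Legendrian isotopy, chosen once and for all, $\leg$ is real analytic \cite[Chapter 6]{ce}.

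Write $\lambda|_L = dg$. On the end over each component of $\leg$, the function $g$ is constant. Translating that end in the $z$ direction by a compactly supported function $\zeta(s)$ changes the constant by $-\int \zeta\,ds$. If $\zeta$ is uniformly small, then $L$ stays embedded. We may therefore assume that, for $s \geq s_0$, the filling is the cylinder over $\leg$ and $g=0$.

\subsection{Simple Sheaves}
\label{ssec:simple}

A \dfn{sheaf} is a complex of sheaves of abelian groups. All functors are derived and all categories are dg categories. In particular, $\End(F)$ is an algebra.

We identify a point of $J^1N = T^*N \times \rr$ having covector $\eta$ and height $t$ with the ray of covectors $\tau(dt-\eta)$, $\tau>0$, on $N \times \rr$. A sheaf $F$ on $N \times \rr$ is \dfn{simple along} a Legendrian $\Xi \subset J^1N$ if its microsupport $SS(F)$, away from the zero section, is the cone on $\Xi$, and its microstalks are shifts of $\zz$. The unit $\zz_\Xi \to \mu hom(F,F)|_\Xi$ is then an isomorphism of sheaves of algebras. Hence microlocalization gives a map of algebras
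\begin{equation} \label{eq:mu}
\mu_F \colon \End(F) \to \Gamma(\Xi; \mu hom(F,F)) \simeq C^*(\Xi).
\end{equation}
This map is natural under isomorphisms and shifts of $F$, restriction to open sets, and pullback along submersions.

Let $T_u$ denote translation by $u$ in the $t$ direction. We use the following existence theorem.

\begin{thm}[\cite{guillermou, gks}] \label{thm:double}
Let $\Xi \subset J^1\rr^m$ be a closed spin Legendrian with vanishing Maslov class. If $u>0$ is less than the length of every Reeb chord of $\Xi$, then there is a compactly supported sheaf on $\rr^{m+1}$ that is simple along $\Xi \cup T_u\Xi$.
\end{thm}

For small $u$, this is Guillermou's doubling construction \cite[Parts 10 and 11]{guillermou}. Increasing $u$ is a Legendrian isotopy, along which the sheaf is transported by \cite{gks}.

\subsection{The Sheaf of a Filling}
\label{ssec:quantization}

The next proposition is a form of the results of \cite{jin-treumann, li}. We give a proof because we need both integer coefficients and compatibility with the boundary.

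\begin{prop} \label{prop:sheaf}
For every admissible filling $L$ of $\leg$, there is a compactly supported sheaf $F_L$ on $\rr^n$, simple along $\leg$, such that $\End(F_L)$ and $C^*(L)$ are equivalent over $C^*(\leg)$.
\end{prop}

\begin{proof}
The formulas $\eta = sy\,dx + z\,ds$ and $t = sz-g$ embed $L$ as a Legendrian $\widetilde L \subset J^1(\rr^{n-1}_x \times \rr_s)$. It has no Reeb chords, since $L$ is embedded. Fix $s_1>s_0$, and choose $T$ so that $|t|<T$ on $\widetilde L \cap \{s \leq s_1\}$.

We close up $\widetilde L$ far away. For large $s_2$, replace the conical part $t=sz$ of its front by $t=\rho(s)z$, and double the result by reflection in $s=s_2$. Here $\rho(s)=s$ for $s \leq s_2-1$, the derivative $\rho'$ is positive for $s<s_2$, and $\rho$ is symmetric about $s_2$. The resulting closed Legendrian $\Xi$ is the double of $L$, so it is spin. Its Maslov class vanishes because the phase map $\det^2 \colon \Xi \to S^1$ is invariant under the reflection and so factors through $L$. Its Reeb chords lie over $s=s_2$, and their lengths are $\rho(s_2)$ times those of $\leg$. For large $s_2$, then, Theorem~\ref{thm:double} applies with $u=2T$.

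Restrict the resulting sheaf to $\{0<s<s_1,\ t<T\}$, a region that misses the front of $T_u\Xi$. Near $t=T$ the sheaf is locally constant and vanishes for large $|x|$, so it is zero there. Extending by zero gives a sheaf $\cF$ on
$$Y = \rr^{n-1} \times (0,s_1) \times \rr$$
that is simple along $\widetilde L$, has bounded support, and vanishes for small $s$. Over $s>s_0$, in the coordinates $(x,s,z=t/s)$, its microsupport has no $ds$ component. By \cite[Proposition 5.4.5]{ks}, it is pulled back there from a compactly supported sheaf $F_L$ on $\rr^n$ that is simple along $\leg$. Naturality of (\ref{eq:mu}) gives a commutative square of algebras
\begin{equation} \label{eq:square}
\begin{array}{ccc}
\End(\cF) & \longrightarrow & C^*(L) \\
\downarrow & & \downarrow \\
\End(F_L) & \longrightarrow & C^*(\leg).
\end{array}
\end{equation}
It remains to show that the top and left arrows are quasi-isomorphisms.

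Let $\cK = \mathcal{H}om(q_2^{-1}\cF, q_1^{-1}\cF)$ on $Y \times Y$, and define $j \colon Y \times \rr \to Y \times Y$ by $j(w,c) = (T_{-c}w, w)$. Every nonzero covector of $SS(\cF)$ has $\tau>0$, so $j$ is non-characteristic for $\cK$. Let $\cH$ be the pushforward of $j^{-1}\cK$ to the strip with coordinates $(s,c)$; this projection is proper on the support. By the estimates of \cite[\S5.4]{ks}, a nonzero covector of $SS(\cH)$ comes from two points $(x,s,\eta,t)$ and $(x,s,\eta',t-c)$ of $\widetilde L$ with $\eta-\eta' = a\,ds$, and it equals
\begin{equation} \label{eq:ss}
\tau(a\,ds - dc), \qquad \tau>0.
\end{equation}
Since $\widetilde L$ has no Reeb chords, $a=0$ forces $c=0$. For $s>s_0$, we have $a=c/s$.

Fix $s_* \in (s_0,s_1)$. Let $\mathcal A$ and $\mathcal B$ be the pushforwards to the $c$-line of $\cH_{\{s \leq s_*\}}$ and $\Gamma_{\{s \leq s_*\}}\cH$, respectively. Both have compact support. Along $s=s_*$, the first cutoff adds non-positive multiples of $ds$ to the microsupport, and the second adds non-negative multiples. By (\ref{eq:ss}), it follows that $\mathcal A$ is locally constant on $c<0$ and that $\mathcal B$ is locally constant on $c>0$. Hence they vanish on those half-lines. Further, neither microsupport contains $+dc$. Therefore
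\begin{equation} \label{eq:vanish}
\mathcal A_0 = (\Gamma_{\{c \geq 0\}}\mathcal A)_0 = 0, \qquad
\Gamma_{\{0\}}(\rr;\mathcal B) = (\Gamma_{\{c \geq 0\}}\mathcal B)_0 = 0.
\end{equation}

Let $\Delta$ be the diagonal embedding of $Y$. By Sato's triangle \cite[\S\S4.3--4.4]{ks}, the fiber of the top arrow of (\ref{eq:square}) is $\Gamma(Y;\Delta^{-1}\cK)$. By proper base change, this is the homotopy limit of the stalks $\mathcal A_0$ as $s_* \to s_1$. The fiber of the left arrow is $\Gamma_{\{s \leq s_*\}}(Y;\mathcal{H}om(\cF,\cF))$. Up to shifts, $\mathcal{H}om(\cF,\cF) = \Delta^!\cK$ and $j^!\cK = j^{-1}\cK$, so this fiber is a shift of $\Gamma_{\{0\}}(\rr;\mathcal B)$. Both fibers vanish by (\ref{eq:vanish}).
\end{proof}

\section{Rigid Sheaves}
\label{sec:rigid}

We now show that the admissible fillings of $\leg$ produce only finitely many sheaves. The Legendrian bounds the size of the stalks, and the condition $H^1(L;\zz)=0$ rules out deformations.

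\subsection{A Model Case}
\label{ssec:model}

Consider the diagrams of abelian groups $F_m = (\zz \xrightarrow{m} \zz)$ for $m \geq 1$. They have the same ranks. Over $\qq$, they are all isomorphic and admit no deformations. Over $\zz$, they are pairwise distinct, so neither a bound on ranks nor rational rigidity gives finiteness. On the other hand, $H^1\End(F_m) = \zz/m$, which vanishes only for $m=1$. The next subsection shows that vanishing of the integral group $H^1\End$ always has this effect.

\subsection{Rigid Complexes over the Integers}
\label{ssec:arithmetic}

Let $R$ be the incidence ring of a finite poset, so that an $R$-module is a diagram of abelian groups indexed by the poset. For a complex $F$ of $R$-modules, write $F(\sigma)$ for its value at $\sigma$.

\begin{defn}
A complex of abelian groups has \dfn{size} at most $b$ if it is quasi-isomorphic to a complex of free abelian groups of total rank at most $b$. A complex $F$ of $R$-modules is \dfn{rigid} if $H^0\End(F)=\zz$ and $H^1\End(F)=0$.
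\end{defn}

Size is subadditive in exact triangles and does not increase on passing to direct summands.

\begin{prop} \label{prop:rigid}
For each $b$, there are only finitely many rigid complexes $F$, up to quasi-isomorphism and shift, such that every $F(\sigma)$ has size at most $b$.
\end{prop}

\begin{proof}
\emph{Step 1: a parameter space.} Let $S_\sigma$ be the module that is $\zz$ at $\sigma$ and zero elsewhere. By induction over the poset, it has a finite resolution by finite sums of the standard projective modules. The complex $F$ has a finite filtration with quotients $F(\sigma) \otimes S_\sigma$. Hence $F$ is quasi-isomorphic to a complex $(P,\alpha)$, where $P$ is a sum of a bounded number of shifted standard projectives.

If the degrees occurring in $P$ have a gap, then the complex splits. One of the two summands is acyclic because $H^0\End(F)=\zz$, and we discard it. Once there are no gaps, only finitely many graded modules $P$ are possible up to shift. Fix one of them.

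Let $E^k$ be the group of $R$-linear endomorphisms of $P$ of degree $k$. It is free abelian of finite rank, and we choose a basis for it. For $\alpha,\beta \in E^1$, define
$$\partial^k_{\alpha\beta} \colon E^k \to E^{k+1}, \qquad \phi \mapsto \beta\phi - (-1)^k \phi\alpha.$$
Let $\mathcal R \subset E^1$ be the set of differentials $\alpha$ for which $(P,\alpha)$ is rigid.

\emph{Step 2: polynomials that detect isomorphism.} Fix $\alpha \in \mathcal R$ and a prime $p$, and let $r = \rk \partial^0_{\alpha\alpha}$. The image of $\partial^0_{\alpha\alpha}$ equals the kernel of $\partial^1_{\alpha\alpha}$, so it is a direct summand of $E^1$. Thus, some $r \times r$ minor $D(\beta)$ of $\partial^0_{\alpha\beta}$ satisfies $p \nmid D(\alpha)$.

Define $\phi(\beta) \in E^0$ as follows. Outside the $r$ columns of the minor, its coordinates are those of $D(\beta)\,\mathrm{id}$. The other coordinates are given by Cramer's rule, so that $\partial^0_{\alpha\beta}\phi(\beta)$ vanishes in the $r$ rows of the minor. Then $\phi$ is polynomial in $\beta$ with integer coefficients, and $\phi(\alpha) = D(\alpha)\,\mathrm{id}$. Set
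$$h_{\alpha,p}(\beta) = D(\beta) \det\nolimits_\zz \phi(\beta).$$
This integer polynomial has two properties:
\begin{enumerate}
\item $p \nmid h_{\alpha,p}(\alpha)$.
\item If $\beta \in \mathcal R$, $\rk \partial^0_{\alpha\beta} \leq r$, and $h_{\alpha,p}(\beta) \neq 0$, then $(P,\alpha) \cong (P,\beta)$ over $\zz[1/h_{\alpha,p}(\beta)]$.
\end{enumerate}
For (2), note that the chosen rows span the row space over $\qq$, so that $\phi(\beta)$ is a chain map.

\emph{Step 3: finiteness over $\qq$.} The map $\partial^1_{\alpha\alpha}$ has rank $\rk E^1 - r$. Choose a minor $D'_\alpha(\beta)$ of $\partial^1_{\alpha\beta}$ of that order with $D'_\alpha(\alpha) \neq 0$. Since $\partial^1_{\alpha\beta}\partial^0_{\alpha\beta}=0$ for $\beta \in \mathcal R$, the rank condition in (2) holds whenever $D'_\alpha(\beta) \neq 0$. Thus, the polynomial $k_\alpha = h_{\alpha,2}D'_\alpha$ is nonzero at $\alpha$, and it vanishes at every $\beta \in \mathcal R$ that is not rationally isomorphic to $\alpha$.

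By the Hilbert basis theorem, finitely many of the $k_\alpha$ generate the same ideal as all of them. Since $k_\beta(\beta) \neq 0$, one of these generators is nonzero at any given $\beta \in \mathcal R$. Hence $\mathcal R$ consists of finitely many rational isomorphism classes. Fix one such class $\mathcal R_0$.

\emph{Step 4: finiteness at all primes at once.} For $\alpha,\beta \in \mathcal R_0$, the rank condition in (2) is automatic. Consider the ideal generated by all $h_{\alpha,p}$ with $\alpha \in \mathcal R_0$ and $p$ prime. It is generated by finitely many of them, belonging to $\alpha_1,\ldots,\alpha_m$. Given $\beta \in \mathcal R_0$ and a prime $q$, we have $q \nmid h_{\beta,q}(\beta)$, so the value of one of the generators at $\beta$ is prime to $q$. Therefore $\beta$ is isomorphic to some $\alpha_i$ over $\zz_{(q)}$.

The $\alpha_i$ are isomorphic to one another over $\zz_{(q)}$ for all but finitely many $q$. Say that two differentials have the same \emph{genus} if they are isomorphic over every $\zz_{(q)}$. We have shown that $\mathcal R_0$ meets only finitely many genera.

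\emph{Step 5: each genus is finite.} Let $O = \ker \partial^0_{\alpha\alpha}$ be the ring of chain endomorphisms of $(P,\alpha)$. If $\beta$ has the same genus as $\alpha$, then $N_\beta = \ker \partial^0_{\alpha\beta}$ is a right $O$-module that is free of rank one at each prime. In particular, it is projective. The evaluation map $N_\beta \otimes_O (P,\alpha) \to (P,\beta)$ is an isomorphism, as may be checked at each prime. Thus $N_\beta$ determines $\beta$ up to isomorphism.

A finitely generated projective $O$-module is determined by its reduction modulo the nilpotent ideal $O \cap \operatorname{rad}(O \otimes \qq)$. The reduction of $N_\beta$ is a lattice of fixed rank over an order in a semisimple $\qq$-algebra. There are finitely many such lattices by the Jordan--Zassenhaus theorem \cite[\S26]{reiner}.
\end{proof}

\subsection{The Cochain Algebras of Fillings}
\label{ssec:cochains}

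Since $\leg$ is analytic, there is a finite triangulation of $S^n = \rr^n \cup \{\infty\}$ for which every compactly supported sheaf that is simple along $\leg$ is constructible. Sheaves constructible for a triangulation are equivalent to complexes of modules over the incidence ring $R$ of its poset of simplices, and $F(\sigma)$ is the stalk at any point of the open simplex $\sigma$. See \cite[Chapter 8]{ks} or \cite[\S4]{gps:morse} for both facts.

\begin{lem} \label{lem:stalks}
There is a number $b$, depending only on $\leg$, that bounds the size of every stalk of every compactly supported sheaf $F$ that is simple along $\leg$.
\end{lem}

\begin{proof}
There are finitely many simplices, so it suffices to treat one point $w \in \rr^n$. Choose a nonzero linear function whose differential has graph transverse to the cone on $\leg$. There are finitely many intersection points. As $F$ has compact support, the microlocal Morse lemma \cite[Propositions 5.4.17 and 7.5.3]{ks} builds $\Gamma(\rr^n;F)$ as an iterated extension of one microstalk for each of them. Each microstalk has size one.

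By the microlocal Bertini--Sard theorem \cite[Proposition 8.3.12]{ks}, the differential of the squared distance from $w$ avoids the cone on $\leg$ near $w$. Perturb this function away from $w$ so that it remains proper, has no new critical points, and has differential transverse to the cone. The same lemma builds the fiber of $\Gamma(\rr^n;F) \to F_w$ from finitely many microstalks. Neither function depends on $F$, so the size of $F_w$ is bounded.
\end{proof}

\begin{thm} \label{thm:cochains}
As $L$ ranges over the admissible fillings of $\leg$, the algebras $C^*(L)$ fall into finitely many equivalence classes over $C^*(\leg)$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:sheaf}, $H^*\End(F_L) \cong H^*(L;\zz)$, so $F_L$ is rigid. By Lemma~\ref{lem:stalks} and Proposition~\ref{prop:rigid}, there are finitely many $F_L$ up to isomorphism and shift. The theorem follows from Proposition~\ref{prop:sheaf} and the naturality of (\ref{eq:mu}).
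\end{proof}

\section{From Cochains to Manifolds}
\label{sec:topology}

Mandell proved that the $E_\infty$ structure on integral cochains determines a simply connected finite complex \cite{mandell}. The endomorphisms of a sheaf carry only an associative product. The main result of this section is that just a finite amount of information is lost.

\begin{thm} \label{thm:homotopy}
Let $\leg$ be a finite complex, possibly empty, and let $X_1, X_2, \ldots$ be simply connected finite complexes containing $\leg$. If the algebras $C^*(X_i)$ are all equivalent over $C^*(\leg)$, then the $X_i$ have only finitely many homotopy types relative to $\leg$.
\end{thm}

If $\leg$ is empty, we replace it by a base point. This is harmless. The proof uses only the rational equivalences and the fact that they come from isomorphisms of integral cohomology, and the rational cochains of a simply connected space have a unique augmentation up to homotopy, since they have a free model on generators of degree at least $2$. In the next two subsections, all spaces, maps, and homotopies are under $\leg$.

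\subsection{Rational Equivalences}
\label{ssec:rational}

An equivalence over $C^*(\leg)$ induces an isomorphism of relative cohomology groups. We first realize this isomorphism by a rational homotopy equivalence. The absolute case, and the iteration in the proof, are due to Campos, Petersen, Robert-Nicoud, and Wierstra \cite{cprw}.

\begin{lem} \label{lem:rational}
Let $X$ and $X'$ be simply connected finite complexes containing $\leg$. An isomorphism $\theta \colon H^*(X,\leg;\qq) \to H^*(X',\leg;\qq)$ that is induced by an equivalence of rational cochain algebras over $C^*(\leg;\qq)$ is also induced by a homotopy equivalence $X'_\qq \to X_\qq$ under $\leg$.
\end{lem}

\begin{proof}
Replace cochains by the naturally quasi-isomorphic commutative algebras of polynomial forms \cite[\S10]{fht}. Let $A$, $A'$, and $C$ be the forms on $X$, $X'$, and $\leg$ that vanish at a base point of $\leg$. By fibrant replacement, $A$ and $A'$ are joined by a zigzag of quasi-isomorphisms of associative algebras over $C$, all of which surject onto $C$.

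Given such a surjection $B \to C$, split its kernel as a complex into $H \oplus K$, where $H$ has zero differential and $K$ is acyclic. Extend this to a splitting of complexes $B = M \oplus K$ with $H \subset M$. A contraction of $K$ transfers the product to an $A_\infty$ structure on $M$ and gives $A_\infty$ quasi-isomorphisms in both directions between $B$ and $M$. Every higher term in the transfer formulas contains the contraction, whose image lies in the ideal $H \oplus K$. Hence $M \to C$ is a strict morphism, and both quasi-isomorphisms commute with the maps to $C$. If $B$ is commutative, then the structure on $M$ and the morphism $M \to B$ are $C_\infty$ \cite{cheng-getzler}.

Composing along the zigzag gives an $A_\infty$ morphism $M \to M'$ over $C$ between the models of $A$ and $A'$. Its linear part is $\theta$ on the kernel $H$ and the identity on the quotient $C$, so it is an isomorphism. Use it to identify $M$ with $M'$. We now have two $C_\infty$ structures $m$ and $m'$ on $M$, which we view as coderivations of the bar construction.

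Let $\mathfrak g_k$ be the space of coderivations whose components have more than $k$ inputs and take values in $H$. We have $[\mathfrak g_k,\mathfrak g_l] \subset \mathfrak g_{k+l}$ and $[m,\mathfrak g_k] \subset \mathfrak g_k$, and
$$m' = e^{\ad a_1} m \quad \text{for some } a_1 \in \mathfrak g_1 \text{ of degree } 0.$$
Precomposition with the first Eulerian idempotent is a projection $\varepsilon$ onto the $C_\infty$ coderivations, that is, those whose components vanish on shuffles. It preserves each $\mathfrak g_k$, and it commutes with the bracket by any $C_\infty$ coderivation \cite{cprw}. (Dually, this is the Poincar\'e--Birkhoff--Witt projection of a tensor algebra onto the free Lie algebra.)

Starting from $m^{(1)}=m'$, suppose that $m^{(k)} = e^{\ad a_k}m$ is $C_\infty$, with $a_k \in \mathfrak g_1$, and that both $m^{(k)}-m$ and $b_k = \varepsilon(a_k)$ lie in $\mathfrak g_k$. Since
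$$m^{(k)} - m = \frac{e^{\ad a_k}-1}{\ad a_k}\,[a_k,m],$$
we have $[a_k,m] \equiv m^{(k)}-m$ modulo $\mathfrak g_{k+1}$. Applying $\varepsilon$ gives $[b_k,m] \equiv m^{(k)}-m$. Set
$$m^{(k+1)} = e^{-\ad b_k}m^{(k)}, \qquad a_{k+1} = \log(e^{-b_k}e^{a_k}).$$
Then $m^{(k+1)} \equiv m$ and $a_{k+1} \equiv a_k-b_k$ modulo $\mathfrak g_{k+1}$, so the induction continues. The product of the $e^{-b_k}$ converges to a $C_\infty$ isomorphism between $m'$ and $m$. It lies over $C$, and its linear part is the identity.

We thus have $C_\infty$ quasi-isomorphisms from $(M,m)$ to $A$ and to $A'$ that have the same composite to $C$ and together induce $\theta$. The bar-cobar construction \cite[\S11.4]{lv} makes them strict. Restoring units and taking a minimal Sullivan model $\mathcal M$ of their common source, we get quasi-isomorphisms from $\mathcal M$ to the forms on $X$ and on $X'$ that agree on $\leg$. The adjoint maps from $X$ and $X'$ to the spatial realization of $\mathcal M$ agree on $\leg$ and are rationalizations \cite[\S17]{fht}. They give the required equivalence.
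\end{proof}

\subsection{Integral Equivalences}
\label{ssec:integral}

A group acts \dfn{unipotently} on a finite-dimensional vector space if it preserves a finite filtration and acts trivially on the successive quotients.

\begin{lem} \label{lem:orbits}
Let a group $U$ act unipotently on a rational vector space $V$. Let $\Gamma \subset U$ be a subgroup that preserves a lattice $V_\zz$ and contains a positive power of each element of $U$. Then each $U$-orbit meets $V_\zz$ in finitely many $\Gamma$-orbits.
\end{lem}

\begin{proof}
Choose a line $\ell$ fixed pointwise by $U$. By induction on dimension, the lemma holds for $V/\ell$. It therefore suffices to consider the lattice points of the orbit that lie on a line $v+\ell$, where $v$ is one such point. If there is a second one, then some $u \in U$ acts on $v+\ell$ by a nonzero translation. So does a power of $u$ in $\Gamma$, and that power has finitely many orbits on the lattice points of the line.
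\end{proof}

Write $\Aut(Z)$ for the group of homotopy classes of self-equivalences of $Z$ under $\leg$. Call an element of $\Aut(Z_\qq)$ \dfn{integral} if it comes from $\Aut(Z)$. In the absolute case, the next lemma follows from Sullivan's arithmeticity theorem \cite{sullivan}.

\begin{lem} \label{lem:powers}
Let $Z$ be simply connected with finitely many nonzero homotopy groups, all finitely generated. If $u \in \Aut(Z_\qq)$ acts unipotently on $\pi_*(Z) \otimes \qq$, then a positive power of $u$ is integral.
\end{lem}

\begin{proof}
We induct on the Postnikov tower. Let $\pi = \pi_k(Z)$ be the top homotopy group, let $Z'$ be the previous stage, and let $\kappa \in H^{k+1}(Z',\leg;\pi)$ be the relative $k$-invariant. Obstruction theory gives an exact sequence of groups
$$H^k(Z',\leg;\pi) \to \Aut(Z) \to \Aut(Z') \times \Aut(\pi),$$
in which the image of the last map is the stabilizer of $\kappa$. It is compatible with the corresponding sequence for $Z_\qq$.

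A unipotent rational matrix has a power with integer entries. Together with the inductive hypothesis, this lets us replace $u$ by a power whose image comes from an element of $\Aut(Z') \times \Aut(\pi)$. That element fixes $\kappa$ modulo torsion, so a further power fixes $\kappa$. We may thus assume that $u = \nu g$, where $g$ is integral and $\nu \in H^k(Z',\leg;\pi) \otimes \qq$. Then
$$u^m = (\nu + g\nu + \cdots + g^{m-1}\nu)\, g^m.$$
Let $N$ be the lattice of integral classes, and choose $d \geq 1$ with $d\nu \in N$. The map $v \mapsto gv+\nu$ permutes the finite set $\frac1d N/N$. Hence the sum in parentheses lies in $N$ for some $m \geq 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
It suffices to find two equivalent terms in any such infinite sequence, so we may pass to subsequences freely. The given equivalences identify the groups $H^*(X_i,\leg;\zz)$. By Lemma~\ref{lem:rational} and universal coefficients, there are rationalizations $X_i \to Q$ to a single space, and identifications of all $H_*(X_i,\leg;\zz)$ with a single graded group $\mathsf H$, such that the induced maps $\mathsf H \to H_*(Q,\leg;\qq)$ coincide.

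Let $Q_k$ be the $k^{th}$ Postnikov stage of $Q$. We prove the following by induction on $k$:
\begin{quote}
After passing to a subsequence, there is a space $Z$ with maps $p_i \colon X_i \to Z$ that exhibit it as the $k^{th}$ Postnikov stage of every $X_i$. Further, if $u_i \colon Z_\qq \to Q_k$ are the induced equivalences, then the group $U \subset \Aut(Z_\qq)$ generated by all $u_i^{-1}u_j$ acts unipotently on $\pi_*(Z) \otimes \qq$.
\end{quote}
For $k=1$, take $Z$ to be contractible.

Assume the claim for $k$. By the Serre spectral sequences of the Postnikov tower, $U$ acts unipotently on each $H_l(Z;\qq)$, and hence on each $H_l(Z,\leg;\qq)$. Consider the graded homomorphisms
$$h_i = (p_i)_* \in \Hom(\mathsf H, H_*(Z,\leg;\zz)).$$
They lie in a finitely generated group. Rationally, they lie in a single $U$-orbit, since $(u_i)_*h_i$ does not depend on $i$. By Lemma~\ref{lem:powers}, we may apply Lemma~\ref{lem:orbits} to the subgroup $\Gamma$ of integral elements of $U$. After passing to a subsequence and composing each $p_i$ with a self-equivalence that represents an element of $\Gamma$, the $h_i$ agree modulo torsion. This can only shrink $U$. On a further subsequence, they all equal one homomorphism $h$.

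The relative Hurewicz theorem identifies $\pi_{k+1}(X_i)$ with $H_{k+2}(Z,X_i)$. The sequence of the triple $(Z,X_i,\leg)$ therefore gives an extension
\begin{equation} \label{eq:extension}
0 \to \coker (h|_{\mathsf H_{k+2}}) \to \pi_{k+1}(X_i) \to \ker (h|_{\mathsf H_{k+1}}) \to 0.
\end{equation}
The Ext group of two finitely generated abelian groups is finite, so we may identify all of these extensions with a single one, having middle term $\pi$. The relative $k$-invariants $\kappa_i \in H^{k+2}(Z,\leg;\pi)$ then all evaluate to the same homomorphism $H_{k+2}(Z,\leg) \to \pi$, namely the one given by (\ref{eq:extension}). By universal coefficients, they take finitely many values, and we may assume that they are equal.

The $X_i$ now have a common $(k+1)^{st}$ stage, by maps that lift the $p_i$ and induce the chosen identifications with $\pi$. By naturality of (\ref{eq:extension}), the new transition maps preserve the subspace $\coker(h|_{\mathsf H_{k+2}}) \otimes \qq$ of $\pi \otimes \qq$. They act on it through the unipotent action of $U$ on $H_{k+2}(Z,\leg;\qq)$. They act trivially on the quotient, which is a subspace of $\mathsf H \otimes \qq$. Thus they generate a group that acts unipotently, and the claim holds for $k+1$.

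Finally, take $k$ greater than $\dim \leg$ and the top degree of $\mathsf H$. The obstructions to lifting $p_i$ through $p_j$ lie in the groups $H^{l+1}(X_i,\leg;\pi_l(X_j))$ for $l>k$, which vanish. A lift $X_i \to X_j$ is an isomorphism on homology through degree $k$, and neither space has homology above that degree. Hence it is a homotopy equivalence relative to $\leg$.
\end{proof}

\subsection{Diffeomorphisms and Isotopies}
\label{ssec:surgery}

A homotopy type may contain infinitely many simply connected manifolds, distinguished by their Pontryagin classes. The Lagrangian condition excludes this.

\begin{prop} \label{prop:surgery}
Let $L_1,L_2,\ldots$ be compact simply connected smooth $n$-manifolds with the same boundary $\leg$, possibly empty. Suppose that
\begin{enumerate}
\item the algebras $C^*(L_i)$ are equivalent over $C^*(\leg)$, and
\item the bundles $TL_i \otimes \ccc$ have stable trivializations that agree over $\leg$.
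\end{enumerate}
If $n \geq 5$, there are finitely many $L_i$ up to diffeomorphism fixing $\leg$. If $n=4$, there are finitely many up to homeomorphism fixing $\leg$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:homotopy}, we may assume that there are homotopy equivalences $L_i \to L_1$ that are the identity on $\leg$. For $n \geq 5$, they define elements of the smooth structure set in the surgery exact sequence \cite[Chapter 10]{wall:surgery}
$$L_{n+1}(\zz) \to \mathcal S(L_1 \text{ rel } \leg) \to [L_1/\leg, G/O].$$
The surgery group $L_{n+1}(\zz)$ acts by connected sum with homotopy spheres, so its orbits are finite \cite{km}. The map $[L_1/\leg,G/O] \to KO(L_1,\leg)$ is finite-to-one, because $G$ has finite homotopy groups. Up to sign, it sends the normal invariant of $L_i$ to the difference class $\delta_i$ of the tangent bundles of $L_i$ and $L_1$, identified along $\leg$. By (2), the complexification of $\delta_i$ vanishes, and so $2\delta_i=0$. Since $KO(L_1,\leg)$ is finitely generated, only finitely many elements of the structure set occur.

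For $n=4$, the topological surgery sequence \cite[Chapter 11]{fq} identifies the whole topological structure set with the finite group $H^2(L_1,\leg;\zz/2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A simply connected spin filling is admissible, so Theorem~\ref{thm:cochains} divides these fillings into finitely many classes, each of which satisfies condition (1) of Proposition~\ref{prop:surgery}. A Lagrangian $L \subset \ccc^n$ has a canonical trivialization $TL \otimes \ccc \cong \ccc^n$. Any two fillings coincide near $\leg$, so condition (2) holds as well. This proves the theorem for $n=4$. For $n \geq 5$, it shows that there are finitely many fillings up to diffeomorphism fixing a collar of $\leg$.

To pass to isotopy, we use Haefliger's unknotting theorem in its relative form \cite{haefliger, hudson}. It states that two proper smooth embeddings of a compact $n$-manifold in a $q$-manifold that are homotopic relative to the boundary are isotopic relative to the boundary, provided that $2q>3(n+1)$ and the embeddings are $(2n-q+2)$-connected. Here $q=2n$. The homotopy exists because the ball is convex, and the embeddings are $2$-connected because $L$ is simply connected.
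\end{proof}

\begin{rem}
The argument gives no explicit bound on the number of fillings, and it says nothing about Hamiltonian isotopy classes or about smooth structures when $n=4$. The spin hypothesis enters only through Theorem~\ref{thm:double}, where it provides integer coefficients.
\end{rem}

\section{Applications}
\label{sec:applications}

It remains to deduce the other three theorems of the introduction.

\subsection{Cohomology Rings and Legendrian Loops}
\label{ssec:rings-loops}

The group $H^1(L;\zz)$ is torsion-free, so a spin filling with $b_1=0$ is admissible. Theorem~\ref{thm:rings} therefore follows from Theorem~\ref{thm:cochains} by taking cohomology.

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
Extend $\psi$ to a Hamiltonian diffeomorphism $\Psi$ of $\ccc^n$ that commutes with dilations outside a compact set. After rescaling, each $\Psi^k(L)$ is a simply connected spin filling of $\leg$. By Theorem~\ref{thm:main}, for some $k>l$ there is a diffeomorphism $f \colon \Psi^k(L) \to \Psi^l(L)$ that fixes $\leg$. Then $\Psi^{-l} f \Psi^k$ gives a diffeomorphism of $L$ that restricts to $\psi^{k-l}$ on $\leg$.
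\end{proof}

\subsection{Closed Lagrangians of Bounded Volume}
\label{ssec:volume}

Here we assume familiarity with wrapped Fukaya categories. Let $W$ be as in Theorem~\ref{thm:volume}. A stable trivialization of $TW$ is in particular a stable polarization, and it defines a $\zz$-graded wrapped Fukaya category $\mathcal W$ over $\zz$. We use three known results:
\begin{enumerate}
\item A closed simply connected spin Lagrangian $L \subset W$ defines an object of $\mathcal W$ whose endomorphism algebra is quasi-isomorphic to $C^*(L)$ \cite{abouzaid}.
\item The finitely many Lagrangian cocores generate $\mathcal W$ \cite{cdgg:generation, gps:descent}.
\item The category of $\mathcal W$-modules is equivalent to an orthogonal direct summand of the category of sheaves on a closed analytic manifold with microsupport in a fixed closed subanalytic isotropic set. This combines the comparison with microlocal sheaves on the core \cite[Theorem 1.4]{gps:morse} with the doubling construction of \cite[\S7]{gps:morse} and \cite{nadler-shende}.
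\end{enumerate}
The possible passage to opposite categories in (3) does not affect the argument.

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Triangulating as in Section~\ref{ssec:cochains}, we obtain from (3) a fully faithful functor $\Phi$ from $\mathcal W$-modules to complexes of modules over the incidence ring of a finite poset. It preserves sums and products. Hence each functor $\Phi(\cdot)(\sigma)$ is corepresented by a compact object, which by (2) is a summand of a finite twisted complex of cocores. Thus, a bound on the sizes of the Floer complexes of $L$ with the cocores gives a bound on the size of every $\Phi(L)(\sigma)$.

We get the former bound from a Crofton-type estimate. Let $D \cong \rr^n$ be a cocore in the completion of $W$, and let $(q,p)$ be cotangent coordinates near it. Choose a compactly supported function $\chi$ on $D$ that equals $1$ near $D \cap W$. For small $a \in \rr^n$, the graph $D_a$ of $d(\chi(q)\langle a,q\rangle)$ is Hamiltonian isotopic to $D$, and $D_a \cap W$ lies in $\{p=a\}$. The area formula for the map $p$ on $L$ gives
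$$\int_{|a|<\epsilon} \#(L \cap D_a)\,da \leq C \operatorname{vol}(L),$$
where $C$ and $\epsilon$ do not depend on $L$. By Sard's theorem, some $D_a$ meets $L$ transversally in a number of points that is bounded in terms of $V$. Since $L$ is closed, these points generate its Floer complex with $D$.

By (1), $\Phi(L)$ is rigid. Proposition~\ref{prop:rigid} now shows that there are finitely many $\Phi(L)$ up to quasi-isomorphism and shift, and hence finitely many algebras $C^*(L)$ up to equivalence. The bundle $TL \otimes \ccc \cong TW|_L$ is stably trivial, so Proposition~\ref{prop:surgery}, with empty boundary, gives finitely many diffeomorphism types.
\end{proof}

\end{document}
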